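# Sobolev spaces on the boundary and quasi-isometric rigidity of random groups at positive density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that random groups in Gromov's model are quasi-isometrically rigid at all sufficiently small positive densities: every self-quasi-isometry is at bounded distance from a left translation. The proof constructs a first-order Sobolev space on the boundary from discrete energies, at a critical exponent. We establish a Poincaré inequality and a regularity theorem for harmonic functions, with constants that stay bounded as the exponent tends to infinity. We then show that the energy is determined, up to such constants, by the topology of the boundary. No Loewner metric is used.

*Keywords: random group, Sobolev space, discrete energy, Menger curve, quasi-isometric rigidity.*

## 1 Introduction and main results

This paper constructs a first-order Sobolev space on the boundary of a random group and uses it to find all quasi-isometries of the group.

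The passage from analysis on a boundary to rigidity has usually relied on a Loewner metric. This is the setting of Pansu's theorem on quaternionic hyperbolic spaces [Pan], and of the theorems of Bourdon–Pajot [BP] and Xie [Xie] on Fuchsian buildings. Such a metric must attain the conformal dimension, and attainment can fail even for combinatorially Loewner self-similar spaces [AE].

Murugan and Shimizu [MS], building on [KZ, Kig], showed on the Sierpiński carpet that discrete energies give a good Sobolev space regardless of attainment. They asked for such a theory on boundaries of hyperbolic groups. We develop it for random groups and show that it can replace the Loewner metric in a rigidity argument.

We recall the model [Gro]. Fix $k\ge2$ and $d\in(0,1)$, and put $q=2k-1$. A *random group at density $d$* is a group $G$ with generators $a_1,\dots,a_k$ and $\lfloor q^{d\ell}\rfloor$ relators, chosen independently and uniformly among the cyclically reduced words of length $\ell$. A property holds *asymptotically almost surely* (a.a.s.) if its probability tends to one as $\ell\to\infty$. For $d<1/2$, the group is a.a.s. hyperbolic and $\partial G$ is the Menger curve [Gro, DGP].

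**Theorem 1.1 (Rigidity).** *For every $k\ge2$ there is $d_0>0$ such that, for $0<d<d_0$, a random group $G$ at density $d$ a.a.s. has the following property: every quasi-isometry $G\to G$ is at bounded distance from left multiplication by an element of $G$.*

**Corollary 1.2.** *Let $G$ be as in Theorem 1.1.*

1. *Every finitely generated group quasi-isometric to $G$ is, modulo a finite normal subgroup, a finite-index subgroup of $G$.*
2. *Two such random groups, possibly with different $k,d,\ell$, are quasi-isometric only if they are isomorphic.*
3. *Every quasisymmetric homeomorphism of $\partial G$ is induced by an element of $G$.*

We compare this with earlier work. Mackay [Mac] showed that for $d<1/8$ the conformal dimension of $\partial G$ has order $d\ell/|\log d|$, which separates infinitely many quasi-isometry classes. Isomorphism rigidity for generic presentations with a fixed number of relators is studied in [KSS, Kap]. Kapovich and Kleiner [KK] found hyperbolic groups that are rigid because their boundaries have few homeomorphisms; this cannot happen for the Menger curve.

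Margolis, Shepherd, Stark and Woodhouse [MSSW] record as open the quasi-isometric rigidity of groups with Menger curve boundary. They conjecture that random groups have the weaker property of graphical discreteness. Theorem 1.1 proves their conjecture for the density model with $d<d_0$.

The analytic result behind Theorem 1.1 is the following. Its objects are defined in §3 and §4. Roughly, $E_n(v)$ is the $\ell^Q$-norm of the mean oscillations of $v$ over the boundary cells of generation $n$.

**Theorem 1.3 (Sobolev space on the boundary).** *For $0<d<d_0$ there are a.a.s. an exponent $Q\asymp d\ell/|\log d|$ and a seminormed space $(\mathcal F,\|\cdot\|)$ of boundary functions with the following properties. Here $K=C|\log d|^C$ and $C=C(k)$.*

1. *Modulo constants, $\mathcal F$ is a reflexive Banach space.*
2. *$\|v\|\le\sup_nE_n(v)\le K\|v\|$ for $v\in\mathcal F$.*
3. *$\mathcal F$ contains non-constant functions, and its Hölder functions are dense in it.*
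4. *$\|u\circ f\|\le K\|u\|$ for every Hölder $u\in\mathcal F$ and every quasi-isometry $f$ of $G$.*

The point of (4) is that $K$ does not depend on $f$.

Three difficulties arise. First, the reflections used in [MS] to match Poincaré and capacity estimates are absent, and we use equidistribution of the relators instead. Second, $Q\to\infty$ with $\ell$, so the regularity estimates must not deteriorate with the exponent. We obtain them by a De Giorgi argument with barriers that vary very slowly on the exceptional set. Third, we need a quantity that quasi-isometries preserve exactly. We use the least oscillation of a function on a cycle that pairs non-trivially with a given cohomology class.

Counting homology classes by oscillation is the idea of total persistence [CEHM]. Here it plays a role like that of the carpet modulus of Bonk and Merenkov [BM]. The construction in §2.3 is in the spirit of the $\ell^p$-cocycles of [BK, Mac], and Lemma 3.5 is analogous to a theorem of Keith and Laakso [KL]. We also use a discrete Morse matching [For], and define winding numbers by averaging as in [BN].

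### 1.1 Overview for the rest of the paper

In §2 we describe the Cayley complex by means of a geodesic spanning tree. In §3 we prove the Poincaré inequality and find the critical exponent. In §4 we construct $\mathcal F$, and in §5 we prove regularity of harmonic functions. Theorem 1.3 is completed in §6 and Theorem 1.1 in §7. Open problems are in §8.

**Notations.** Put
$$N=\ell\lfloor q^{d\ell}\rfloor,\quad \lambda=\lceil10\log N\rceil,\quad \sigma=\Big\lceil\frac{\log N}{|\log d|}\Big\rceil,\quad \tau=\Big\lfloor\frac{\log_qN}{100}\Big\rfloor,$$
$$m=\ell/\sigma,\quad L=\ell m^{-1/2},\quad L_1=\ell m^{-1/4},\quad \kappa=5\lambda/\ell,\quad \varepsilon=m^{-1/200}.$$
Lengths are rounded to integers when necessary. We first take $d$ small, which makes $m$ large, and then take $\ell$ large.

Constants $c,C$ depend only on $k$. The constant $C_G$ may depend on the presentation, and $C_f$ also on a map $f$. The letter $K$ denotes a quantity $C(\log m)^C$ that may change from line to line, and $A\lesssim B$ means $A\le KB$. Thus $\lambda/\sigma\lesssim1$ and $\kappa\lesssim1/m$, while $K$ is smaller than any fixed power of $m$.

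All exponents $p$ lie in $[\sigma/2,2\sigma]$. Hence a multiplicity $\ell^C$ or $q^{C\sigma}$ in a sum of $p$-th powers changes its $p$-th root by a bounded factor. We write $\mathbf e(t)=\exp(2\pi\sqrt{-1}\,t)$.

## 2 Preliminaries

### 2.1 Random presentations

A *position* is one of the $2N$ cyclic permutations of the relators and their inverses, counted with multiplicity.

**Lemma 2.1.** *Let $\mathfrak S$ be a deterministic family of at most $\exp(N^{1/10})$ sets of cyclically reduced words of length $\ell$. A.a.s. the following hold.*

- (R1) *Distinct positions have distinct prefixes of length $\lambda$.*
- (R2) *For each $S\in\mathfrak S$, the proportion of positions in $S$ is within $N^{-1/3}$ of the uniform probability of $S$.*
- (R3) *The total numbers of occurrences of $a_1^{\pm1},\dots,a_k^{\pm1}$ are pairwise distinct.*
- (R4) *The positions remain distinct when exponents are erased.*

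*Proof.* A relator is a non-backtracking walk conditioned on an event of probability at least $2/3$. Given the past of the walk, a prescribed letter has probability at most $1/3$, and a prescribed unsigned letter at most $2/3$. If two given positions violate (R1), at least $\lambda/2$ letters are determined by earlier ones. If they violate (R4), at least $\ell/2-1$ unsigned letters are. Union bounds give (R1) and (R4).

Hoeffding's inequality for the independent relators bounds the failure probability in (R2) by $2\exp(-N^{1/4})$ for each $S$.

For (R3), the difference of two letter counts in one relator is a symmetric random variable. Resampling three consecutive letters shows that it is non-zero with probability at least $c$. The Erdős–Littlewood–Offord inequality then shows that the sum over all relators is a.a.s. non-zero. ∎

We assume (R1)–(R4) from now on. The family $\mathfrak S$ consists of the sets defined by a prefix of length at most $2\tau$, and of the sets specified in the proof of Theorem 3.4.

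Let $X$ be the Cayley complex. By (R1) and small cancellation theory [LS, MW], $G$ is torsion-free and hyperbolic, $X$ is contractible, and faces embed. Two distinct faces are disjoint or meet in a path of length less than $\lambda$. Each vertex lies on $N$ faces. By (R2), the number of faces containing a given reduced path of length $1\le j\le2\tau$ is
$$(1+o(1))\,(N/k)\,q^{1-j}.\tag{2.1}$$

### 2.2 A geodesic spanning tree

The *height* $|x|$ of a vertex is its distance from the identity. For each $x\ne1$ choose a neighbour of height $|x|-1$ as its parent. This gives a spanning tree. The other edges are *top edges*, and their endpoints are *peaks*.

Let $\Omega$ be the set of tree rays from $1$. The *cone* $C(x)$ consists of $x$ and its descendants. The same symbol denotes the set of rays through $x$.

**Lemma 2.2.**

1. *There is a bijection $e\mapsto R_e$ from top edges to faces. The boundary of $R_e$ consists of $e$, two tree paths of length at least $\ell/2-\lambda-1$ descending from the ends of $e$ (the sides), and a path of length less than $\lambda$ (the rung).*
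2. *Each peak lies on one top edge, and distinct peaks are at tree distance at least $\ell/4$.*
3. *If $\partial R_e$ ascends $\lambda$ consecutive tree edges, it keeps ascending until it reaches $e$.*

*Proof.* Let $z$ be the last common ancestor of the ends of $e$. The tree paths from $z$, together with $e$, form an embedded loop made of two geodesics from $z$ to a point $z'\in e$.

By [MW, Theorem 9.4], a reduced diagram for this loop is of one of three kinds: a single cell; a ladder whose two end cells each have one interior piece; or a diagram with at least three cells that each have one outer path and at most three interior pieces. The outer path of any such cell is longer than $\ell/2$. It is therefore not geodesic, and contains $z$ or $z'$ in its interior. This excludes the third case. Let $R_e$ be the cell containing $z'$. Its outer path is longer than $\ell-\lambda$ and consists of two geodesics of length at most $\ell/2$. This gives the stated shape.

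Since $e$ is the highest top edge of $R_e$, the map is injective. By induction on the highest top edge, the loops $\partial R_e$ span the finite mod 2 cycles of the graph. Face boundaries are independent because $X$ is contractible, so the map is onto.

If two peaks are at tree distance less than $\ell/4$, their faces share the $\lambda$ edges below their last common ancestor and so coincide. The two sides of a face do not overlap, so the peaks are equal. This proves (2). For (3), an ascending path of length $\lambda$ avoids the descending side and does not fit in the rung. It therefore ends on the ascending side. ∎

A vertex is *safe* if its cone contains no peak at depth at most $2\lambda$. By (2), every vertex has at least two safe children. By (3), a face boundary that enters a safe vertex from its parent keeps ascending to its own top edge.

A face is *rooted* if its rung contains no top edge. For each face $R$ fix a lowest vertex $x_R$, its *foot*, and put $h(R)=|x_R|$. The foot lies on the rung. For $i=1,2$, let $R^i_s$ be the vertex at distance $s$ from $x_R$ along $\partial R$, towards side $i$. Orient $\partial R$ so that it ascends side 1. The *inner arcs* are given by $L\le s\le\ell/2-L$. Put
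$$C^i_R(s)=C(R^i_s),\qquad U^i_R[s,s']=C^i_R(s)\setminus C^i_R(s'),\qquad U^i_R=U^i_R[\ell/9,\ell/3].$$
The *tube* of $R$ is $C^1_R(L/2)\cup C^2_R(L/2)$. A face $R'\neq R$ is a *successor* of $R$ if it comes within $L/20$ of an inner arc.

**Lemma 2.3.** *The ball of radius $L/4$ about an inner vertex $R^i_s$ contains no peak. A successor that comes within $L/20$ of $R^i_s$ is rooted and lies, together with its tube, in $U^i_R[s-L/10,s+L/10]$. Distinct successors have disjoint tubes.*

*Proof.* The face of a peak within tree distance $L/4$ would share $\lambda$ edges with $R$. It would then be $R$, whose peaks are farther away.

Follow a successor downwards from a point near $R^i_s$. It can run along $R$ for fewer than $\lambda$ steps, so its rung lies in the ball. Hence it is rooted, and the same bound on pieces gives the inclusion. If the tubes of two successors meet, a common tree path runs along both faces for at least $L/2-L/20-\lambda>\lambda$ edges, so they are equal. ∎

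The same argument shows that faces with feet at one height have disjoint tubes. It also shows:

$$\text{for feet in a height interval of length }2\ell,\text{ the cones }C^i_R(\ell/10)\text{ have overlap at most }C.\tag{2.2}$$

### 2.3 Spreading a function

A *form* $\eta$ is an antisymmetric real function on oriented edges. We write $\eta(\gamma)$ for its sum along a path, call $\eta(\partial R)$ its *period* on $R$, and let $\hat\eta(x)$ be its sum along the tree path from $1$ to $x$. The increments of a function $v$ define a form $\nabla v$. If all periods of $\eta$ vanish, then $\eta=\nabla\hat\eta$.

Let $\eta_R$ be the form with period $1$ on $R$ that is spread uniformly over the two arcs $[\ell/8,\ell/4]$. Let $\eta^i_R$ be the form on the $i$-th of these arcs whose primitive rises linearly from $0$ to $1$.

Suppose $\eta_0$ is supported on the inner arcs of $R$ and $|\eta_0|\le1/\ell'$. Let $\mathcal G_1$ be the set of successors of $R$ that share an edge with its support. Define inductively
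$$\eta_j=-\sum_{R'\in\mathcal G_j}\eta_{j-1}(\partial R')\,\eta_{R'},$$
and let $\mathcal G_{j+1}$ consist of the successors of the faces $R'\in\mathcal G_j$ that share an edge with the support of $\eta_{R'}$. Lemma 2.3 gives the following.

- (S1) The faces of $\mathcal G_j$ have disjoint tubes, nested in those of $\mathcal G_{j-1}$. There are at most $(\ell N)^j$ of them, with feet below height $h(R)+j\ell/2$.
- (S2) The periods of $\eta_0+\dots+\eta_{j-1}$ vanish off $\{R\}\cup\mathcal G_j$. On $\mathcal G_j$ they are at most $(\lambda/\ell')\kappa^{j-1}$.
- (S3) The primitives of these sums take values in the convex hull of the range of $\hat\eta_0$.

For (S3), before the correction at $R'$ the primitive is constant on each cone of its tube, and the period is the difference of the two constants. The correction interpolates between them. So (S3) persists if, in the last step, $\hat\eta_{R'}$ is replaced by any $[0,1]$-valued function supported in the first cone, or by minus such a function supported in the second.

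If $\eta_0(\partial R)=0$, then $\sum_j\eta_j=\nabla\chi$, and we call $\chi$ the *spreading* of $\hat\eta_0$. It is constant across top edges, and its increments at height $h(R)+t$ are at most $Ce^{-t/\ell}/\ell'$.

In the ball of Lemma 2.3, "down" means "towards $R^i_{s-L/4}$". Thus $\chi$ depends only on $(R,x_R,\eta_0)$, equivariantly under $G$. We use three spreadings:

- $\chi_R^0$, which rises linearly from $0$ to $1$ along both arcs $[L,2L]$;
- $\chi_R$, which does the same along both arcs $[4L,5L]$;
- $\chi^*_R$, a bump of slope $C/\ell$ on side 1, equal to $1$ on $U^1_R$ and to $0$ on $U^2_R$.

## 3 Discrete energies and the Poincaré inequality

Write $N_p=N^{1/p}$, and define $p_1<2\sigma$ by $N_{p_1}=1/(4\kappa)$. In this section $p\in[\sigma/2,p_1]$. Then $m\lesssim N_p$ and $q^{-\tau/p}\le\varepsilon$.

### 3.1 Energies

For a form $\omega$, let $g_\omega(x)$ be the largest value of $|\omega(\gamma)|$ over reduced paths from $x$ of length at most $\sigma$. Put
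$$\|\omega\|_p=\|g_\omega\|_{\ell^p},\qquad \mathcal N_n(\omega)=\Big(\sum_{|x|=n}g_\omega(x)^p\Big)^{1/p},\qquad \mathcal N(\omega)=\sup_n\mathcal N_n(\omega).$$

Let $\mu_x$ be the law of the ray from $x$ that moves to a uniformly chosen child at each step. We identify $v\in L^p(\Omega,\mu_1)$ with the vertex function $v(x)=\int v\,d\mu_x$, and write $g_v$ and $\mathcal N(v)$ for the quantities of $\nabla v$. Put
$$o_v(x)=\Big(\iint|v(\xi)-v(\xi')|^p\,d\mu_x\,d\mu_x\Big)^{1/p},\qquad E_n(v)=\Big(\sum_{|x|=n}o_v(x)^p\Big)^{1/p}.$$
If $y\in C(x)$ has depth at most $\sigma$, then $|v(y)-v(x)|\le Co_v(x)$.

**Lemma 3.1.** *Consider the faces with $h(R)=n$, and take $\ell^p$-norms over them.*

1. *The largest $|\omega(\gamma)|$ over subpaths of $\partial R$ has norm $\lesssim N_p\,\mathcal N(\omega)$.*
2. *For rooted faces and $\tau\le s<s'\le\ell/2$, the largest $|\omega(\gamma)|$ over subpaths of the arcs $[s,s']$ has norm $\lesssim(\varepsilon N_p+(s'-s)/\sigma)\,\mathcal N(\omega)$.*

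*Only the values of $g_\omega$ on the faces considered enter these bounds.*

*Proof.* Bound the integral by the sum of $g_\omega$ at every $\sigma$-th vertex, and use Minkowski's inequality. A vertex at distance at least $2\lambda$ from the foot determines the face. There are $\lesssim1$ other terms. Their multiplicity is at most $N$ in (1), and at most $CNq^{-\tau}$ in (2) by (2.1). ∎

**Lemma 3.2.**

1. *If $\mathcal N_n(\omega)$ grows at most polynomially, then $\hat\omega$ has a limit $v\in L^p(\Omega)$ along almost every ray, and*
$$\Big(\sum_{|x|=n}\|v-\hat\omega(x)\|^p_{L^p(\mu_x)}\Big)^{1/p}\le\sum_{j\ge0}2^{-j/2}\mathcal N_{n+j\sigma}(\omega).\tag{3.1}$$
*In particular $E_n(v)\lesssim\mathcal N(\omega)$. If $\omega$ has no periods, then $\|\nabla v\|_p\lesssim\|\omega\|_p$.*
2. *If $\mathcal N(v)<\infty$, then $\mathcal N_n(v)\lesssim\max_{|i-n|\le\ell}E_i(v)+m^{-1}\mathcal N(v)$. Hence $\mathcal N(v)\lesssim\sup_nE_n(v)$.*

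*Proof.* For (1), sum the increments along the random ray in steps of length $\sigma$. A vertex at depth $j\sigma$ is visited with probability at most $2^{-j\sigma}$. The argument also applies to any subfamily of the cones.

For (2), tree increments are controlled by $o_v$. A top edge $e$ lies in the rungs of at least $cN$ faces, and a rung contains at most one top edge. On each such face, the increment across $e$ is minus the sum of the increment across that face's own top edge and the increments along two tree paths. Average over these faces and count as in Lemma 3.1. The increments across top edges of height about $n$ have norm $\lesssim N_p^{-1}\mathcal N(v)+\max_iE_i(v)$. ∎

The *window* of a position is the word formed by its last $\tau$ letters followed by its first $\tau$ letters. A set $\mathcal A$ of positions is *rich* if every reduced word of length $2\tau$ is the window of at least $K^{-p}Nq^{-2\tau}$ members of $\mathcal A$. The set of all positions is rich.

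Let $\mathcal A_n$ be the set of rooted faces with $h(R)=n$ whose boundary, read from the foot in some direction, belongs to $\mathcal A$. Put $W_v(R)=v(R^1_\tau)-v(R^2_\tau)$.

**Lemma 3.3.** *If $\mathcal A$ is rich and $\mathcal N(v)<\infty$, then*
$$E_n(v)\lesssim N_p^{-1}\|W_v\|_{\ell^p(\mathcal A_n)}+\varepsilon\,\mathcal N(v).\tag{3.2}$$
*If some non-constant $v$ has $\mathcal N(v)<\infty$, then $N_p\lesssim m$.*

*Proof.* Let $|x|=n$. All but at most one of its descendants at depth $\tau$ are safe. Put $\Delta(x)^p=q^{-2\tau}\sum|v(y)-v(y')|^p$, summing over safe pairs at that depth above different children of $x$. Safe pairs above the same child can be compared through a third vertex. Therefore
$$o_v(x)\le C\Delta(x)+Cq^{-\tau/p}\Big[\Big(\sum_yo_v(y)^p\Big)^{1/p}+\max_y|v(y)-v(x)|\Big],$$
where $y$ runs over depth $\tau$. The last term has norm $\lesssim\varepsilon\mathcal N(v)$ over $x$. Every face through the tree path from $y$ to $y'$ is rooted at $x$, so richness gives (3.2).

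Now $W_v(R)$ is also the increment along the rest of $\partial R$. Lemmas 3.1(2) and 3.2(2) give $\mathcal N(v)\lesssim(\varepsilon+m/N_p)\mathcal N(v)$, which proves the last claim. ∎

### 3.2 Capacity of a face

Put $T_R=\{\chi^0_R\ge1/2\}$. This set contains both cones $C^i_R(3L)$, and its $\sigma$-neighbourhood lies in the tube of $R$. Define
$$b_p(R)=\inf\{\|\omega\|_p:\ \omega\text{ is supported in }T_R,\text{ has period }1\text{ on }R,\text{ and has no other period}\}.$$
This depends only on the position read from $x_R$. Every position occurs, since faces through $1$ are rooted there. Put $b_p=\max_Rb_p(R)$.

Suppose $\eta(\partial R)=1$ and $\eta$ is supported within $L/30$ of the arcs $[4L,\ell/2-L]$. Cancelling its other periods in the disjoint tubes of the successors gives
$$b_p(R)\le\|\eta\|_p+\Big(\sum_{R'\ne R}|b_p(R')\,\eta(\partial R')|^p\Big)^{1/p}.\tag{3.3}$$

Assume $b_p<\infty$. The same cancellation, applied to $\eta^i_R$, gives forms $\omega^i_R$ supported in $U^i_R$ whose only period is $\pm1$ on $R$. The sum $\omega^1_R+\omega^2_R$ is the gradient of a function with non-constant boundary values. By Lemma 3.3,
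$$N_p\lesssim m,\qquad\text{and hence}\qquad\|\omega^i_R\|_p\lesssim1+b_p.\tag{3.4}$$

**Theorem 3.4 (Poincaré inequality).** *If $2\le b_p<\infty$, then $\mathcal N(v)\lesssim\|\nabla v\|_p/(m\,b_p)$.*

*Proof.* Write $b=b_p$ and $\mathcal N=\mathcal N(v)$, and assume $\|\nabla v\|_p<\infty$. For a vertex function $\chi$, define the form $\chi\nabla v$ using the mean of $\chi$ on each edge. Summation by parts gives, for $x\in\gamma$,
$$|(\chi\nabla v)(\gamma)-\chi(x)\nabla v(\gamma)|\le2\operatorname{Var}_\gamma(\chi)\operatorname{osc}_\gamma v,\tag{3.5}$$
where $\operatorname{Var}_\gamma$ is total variation along $\gamma$.

*Step 1: faces of large capacity.* The form $\chi_R\nabla v$ is supported in $T_R$. Let $P(R)$ be its period on $R$. Its other periods lie on the families $\mathcal G_j$, where they are at most $C(\lambda/L)\kappa^{j-1}\operatorname{osc}_{\partial R'}v$. Cancel them one generation at a time, and take norms over the rooted faces with $h(R)=n$. By (S1) and Lemma 3.1(1),
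$$\|b_p(R)P(R)\|_{\ell^p}\lesssim\|\nabla v\|_p+b\,m^{1/2}\mathcal N.$$
By Lemma 3.1(2), $P+W_v$ has norm $\lesssim\varepsilon m\mathcal N$. Hence
$$\|b_p(R)W_v(R)\|_{\ell^p}\lesssim\|\nabla v\|_p+\varepsilon\,b\,m\,\mathcal N.\tag{3.6}$$

We cannot apply (3.2) yet, since the positions of large capacity need not form a rich set.

*Step 2: a local substitute for capacity.* For a word $w$ of length $2\tau$, define $\nu_0(w)$ by
$$\nu_0(w)^p=N^{-1}\sum_{\rho\text{ with window }w}(b_p(\rho)/b)^p.$$
Let $\nu(w)$ be the least integer power of $2$ that is at least $\max(\nu_0(w),1/m)$. Then $\sum_w\nu(w)^p\le C^p$.

A *fork* is a reduced tree path of length $2\tau$ whose lowest vertex is its midpoint. We evaluate $\nu$ on its label. For a face $R$ with position $\rho$, put
$$\Phi(\rho)=\inf_\eta\Big\{\|\nu(V)\eta(V)\|_{\ell^{\lceil p\rceil}(\text{forks }V)}+\varepsilon\|\eta\|_{\lceil p\rceil}\Big\},$$
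where $\eta$ ranges over the forms allowed in (3.3). These norms have at most $q^\ell$ non-zero terms, so they are within a factor $2$ of the $\ell^p$-norms.

The period of $\eta$ on a successor is its integral over the fork at the foot, plus integrals over the arcs $[\tau,L]$. So (3.3) and Lemma 3.1(2) give
$$b_p(\rho)\lesssim b\,m\,\Phi(\rho).\tag{3.7}$$

*Step 3: a rich set.* Apply (3.3) with $\eta=\eta_R$ to a face of capacity $b$. Each position occurs at most $\ell$ times among the successors involved, so $b\lesssim m^{-1}(\sum_\rho b_p(\rho)^p)^{1/p}$. By (3.4), a proportion at least $K^{-p}$ of the positions has $b_p(\rho)\ge b/K$. By (3.7), these positions belong to
$$\mathcal A=\{\rho:\Phi(\rho)\ge1/(K_1m)\}$$
for a deterministic $K_1\lesssim1$.

By Lemma 2.3, $\Phi(\rho)$ can be computed in the Cayley tree of the free group. It depends only on $\nu$, on $\lceil p\rceil$, and on the letters of $\rho$ at distance at least $L$ from the foot. So each possible pair $(\nu,\lceil p\rceil)$ defines a deterministic set of words. There are at most $\exp(N^{1/20})$ such pairs. We include these sets in $\mathfrak S$, together with their intersections with each prescribed window.

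Conditionally on the distant letters, each window has probability at least $cq^{-2\tau}$. Since $K^{-p}q^{-2\tau}\ge N^{-1/10}$, two applications of (R2) show that $\mathcal A$ is rich.

*Step 4: conclusion.* Let $R\in\mathcal A_n$. Let $\zeta$ equal $1$ on its arcs $[4L,\ell/2-L]$ and decrease linearly to $0$ at distance $L/40$ from them. For $\eta=\zeta\nabla v$, the definition of $\mathcal A$ gives
$$|\eta(\partial R)|\lesssim m\big(\|\nu(V)\eta(V)\|_{\ell^p}+\varepsilon\|\eta\|_p\big).$$
By Lemma 3.1(2), $\eta(\partial R)+W_v(R)$ has norm $\lesssim\varepsilon m\mathcal N$. By (3.5), $|\eta(V)|\le|\nabla v(V)|+C(\tau/L)\operatorname{osc}_Vv$. Replacing $\nu$ by $2\nu_0$ costs at most $Km^{-1}q^{2\tau/p}\mathcal N\lesssim\varepsilon\mathcal N$. Thus
$$m^{-1}\|W_v\|_{\ell^p(\mathcal A_n)}\lesssim\|\nu_0(V)\nabla v(V)\|_{\ell^p}+\varepsilon\mathcal N,$$
where $V$ runs over the forks that meet the supports of these forms.

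All faces through such a fork are rooted at its midpoint, at a height in $[n,n+\ell]$. By the definition of $\nu_0$ and (3.6), the right side is $\lesssim\|\nabla v\|_p/(mb)+\varepsilon\mathcal N$. Apply (3.2) and Lemma 3.2(2), and absorb $\varepsilon\mathcal N$. ∎

### 3.3 The critical exponent

Spreading $\eta_R$ shows, by (S1) and (S2), that $b_p<\infty$ for $p$ near $p_1$. By (3.4), $b_p=\infty$ for $p$ near $\sigma/2$. Since $b_p$ is non-increasing, we may define
$$Q=\inf\{p:b_p<\infty\}\in(\sigma/2,p_1).$$

**Lemma 3.5.** *$b_p\to\infty$ as $p\downarrow Q$.*

*Proof.* Otherwise pointwise limits give, for each position, an admissible form of finite $Q$-norm. Fix a large $H$. Restrict each form to a ball about the foot, of integer radius in $[H/2,2H]$. This creates new periods near the boundary sphere, whose $\ell^Q$-norm is at most some $\delta(H)$ tending to $0$. Up to translation there are finitely many such restrictions. So for some $p<Q$, the new periods all have $\ell^p$-norm at most $2\delta(H)$.

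Start with $\eta_R$ and cancel its unwanted periods repeatedly with these finite forms. At step $j$, choose the radii so that the new periods lie within $3\ell$ of height $h(R)+jH$. The overlap at each step is at most $C_G$, independently of $H$. For large $H$ the periods therefore decay geometrically in $\ell^p$, and the series converges.

The first correction is supported where $\chi^0_R=1$. On a face produced at step $j$, together with its tube, $\chi^0_R$ varies by at most $C_Ge^{-jH/\ell}$. Hence the whole series is supported in $T_R$. This gives $b_p<\infty$, a contradiction. ∎

## 4 The Sobolev space

From now on the exponent is $Q$. Fix a non-principal ultrafilter $\mathcal U$ on $\mathbb N$, and define
$$\mathcal F=\{v\in L^Q(\Omega):\mathcal N(v)<\infty\},\qquad \|v\|^Q=\lim_{\mathcal U}\frac1n\sum_{i<n}E_i(v)^Q.$$
The seminorm is defined whenever $\sup_nE_n(v)<\infty$. It vanishes on locally constant functions.

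For a top edge $\{x,y\}$, consider $\iint|v(\xi)-v(\xi')|^Q\,d\mu_x\,d\mu_y$. Membership in $\mathcal F$ means that $E_n(v)$ and the sums of these integrals at each height are bounded. Hence $\mathcal F$ is closed under Lipschitz functions of finitely many of its elements.

A *system of potentials* is a family of functions $\theta^i_R:\Omega\to[0,1]$ with the following properties. We write $\theta_R=\theta^1_R$ and $U_R=U^1_R$.

- (P1) $\theta^i_R=0$ off $C^i_R(\ell/9)$, and $\theta^i_R=1$ on $C^i_R(\ell/3)$.
- (P2) $\theta^1_R+\theta^2_R\in\mathcal F$ and $\|\theta^i_R\|\lesssim1/m$.
- (P3) For each finitely supported form $\eta$, the function $\operatorname{Ext}\eta=\hat\eta-\sum_R\eta(\partial R)\theta_R$ belongs to $\mathcal F$.

**Theorem 4.1.** *A system of potentials exists. Moreover,*
$$\mathcal N(v)\lesssim\liminf_{n}\max_{|i-n|\le\ell}\mathcal N_i(v)\quad(v\in L^Q),\tag{4.1}$$
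$$\mathcal N(v)\lesssim\liminf_n\Big(\frac1n\sum_{i<n}E_i(v)^Q\Big)^{1/Q}\le\|v\|\lesssim\mathcal N(v)\quad(v\in\mathcal F).\tag{4.2}$$

*Proof.* For $p>Q$ close to $Q$, let $\beta_R$ be the boundary function of the primitive of $\omega_R^1+\omega_R^2$. By (3.4), Lemma 3.2 and Theorem 3.4, $\mathcal N(\beta_R)\lesssim1/m$. Let $p\downarrow Q$ along a sequence for which all the vertex functions $\beta_R$ converge. Keep the notation for the limits, and put $\theta^i_R=\beta_R\mathbf 1_{C^i_R(\ell/9)}$. Then (P1) and (P2) hold.

The form $\eta-\sum\eta(\partial R)\omega^1_R$ has no periods. Apply Theorem 3.4 to it and let $p\downarrow Q$. The term $\|\eta\|_p/b_p$ disappears by Lemma 3.5, and we obtain (P3). If the periods of $\eta$ lie on faces with feet in a height interval of length $2\ell$, then (2.2) also gives
$$\mathcal N(\operatorname{Ext}\eta)\lesssim m^{-1}\|\eta(\partial R)\|_{\ell^Q}.$$

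Let $\eta_n$ be the restriction of $\nabla v$ to the ball of radius $n$, and put $v^{[n]}=v(1)+\operatorname{Ext}\eta_n$. By Lemma 3.1(1), $\mathcal N(v^{[n]})\lesssim\max_{|i-n|\le\ell}\mathcal N_i(v)$. Along a sequence where this is bounded, $v^{[n]}\to v$ in $L^Q$, because the potentials used have bounded overlap and exponentially small $L^Q$-norms. This proves (4.1). Combining it with Lemma 3.2 gives (4.2).

Finally, truncate $\beta_R$ to $[0,1]$. The change belongs to $\mathcal F$ and is supported in $U^1_R\cup U^2_R$. No top edge joins these two sets, since $\chi^*_R$ is constant across top edges. So each half of the change belongs to $\mathcal F$, and (P1)–(P3) persist. ∎

The last argument also shows that $\mathbf e(\theta_R)\in\mathcal F$. By (4.2), $\mathcal F$ modulo constants is complete. It is uniformly convex by Clarkson's inequality. This proves Theorem 1.3(1) and (2).

We record four consequences, valid for any system of potentials.

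**(F1) Superposition.** If the faces involved have disjoint tubes, or feet in a height interval of length $2\ell$, then $\|\sum c_R\theta^i_R\|\lesssim m^{-1}\|c\|_{\ell^Q}$. This follows from bounded overlap. In the second case we also have $\sup_nE_n(\sum c_R\theta_R^i)\le C_G\|c\|_{\ell^Q}$.

**(F2) Infinite forms.** Suppose $\mathcal N(\omega)<\infty$, and the $\ell^Q$-norm of its periods at height $n$ decays exponentially. Then $\operatorname{Ext}\omega\in\mathcal F$. Indeed, the extensions of its restrictions to balls are bounded in $\mathcal F$ by (F1), and converge in $L^Q$. By (P2), any of the $\theta^1_R$ may be replaced by $-\theta^2_R$.

**(F3) Continuity.** Let $v\in\mathcal F$, let $\{x,y\}$ be a top edge, and let $x',y'$ be the $\lambda$-th ancestors of $x,y$. Then
$$|v(x)-v(y)|\le\operatorname{osc}_{C(x')}v+\operatorname{osc}_{C(y')}v.$$
To see this, pass from $\{x,y\}$ to the top edges of the other faces through it, and repeat $j$ times. This gives $(cN)^j$ top edges between the two cones, below height $|x|+j\ell$. Since $\mathcal N(v)<\infty$, the smallest increment across them tends to zero.

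Call $v$ *Hölder with rate $\gamma$* if $\operatorname{osc}_{C(x)}v=O(e^{-\gamma|x|})$. For Hölder $v\in\mathcal F$, all edge increments decay exponentially. So the vertex function extends continuously to $G\cup\partial G$.

**(F4) Approximation.** For $v\in\mathcal F$ we have $\|v^{[n]}\|\lesssim\|v\|$. By reflexivity and Mazur's lemma, convex combinations of the $v^{[n]}$ converge to $v$ in $\mathcal F$. If $v$ is Hölder, then $v^{[n]}\to v$ uniformly, by (2.2).

## 5 Regularity of harmonic functions

Let $\vartheta_R$ minimize $\|\cdot\|$ on $\theta_R+\mathcal F$. The functions $\vartheta_R-\theta^1_R$ and $\vartheta_R+\theta^2_R$ belong to $\mathcal F$ and have seminorm $\lesssim1/m$. On a cone disjoint from $U^1_R$, respectively $U^2_R$, they differ from $\vartheta_R$ by a constant.

### 5.1 Comparison and Hölder continuity

We say that $w$ is a *truncation of $v$ by $\psi$* if, on each cone of some fixed height, either $w=0$ or $w=(v-\psi-\text{const})_+$.

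**Lemma 5.1.** *If $w\in\mathcal F$ is a truncation of $\pm\vartheta_R$ by $\psi$, then $\|w\|\le4\|\psi\|$.*

*Proof.* For two points in one such cone, let $s,r,z$ be the increments of $\pm\vartheta_R,\psi,w$. Then $z$ lies between $0$ and $s-r$. We claim that
$$|z/2|^Q\le|s|^Q-|s-z|^Q+2|r|^Q.$$
If $|z|\le2|r|$, this follows from $|s-z|\le\max(|r|,|s|)$. Otherwise assume by symmetry that $z>2|r|$, so $s\ge z/2$. Either $s\ge z$ and $s^Q-(s-z)^Q\ge z^Q$, or $|s-z|\le|r|$. This proves the claim. Integrate it and use minimality. ∎

**Lemma 5.2.** *Each $\vartheta_R$ is Hölder with rate $\gamma=K^{-Q}$.*

*Proof.* Give an edge at height $n$ the length $e^{-n/\ell}/\ell$. Fix a ray, and let $\varrho$ be the distance to its end in this metric. Then $\varrho(x)\ge ce^{-|x|/\ell}$, and the two are comparable on the ray.

The function $\chi^*_{R'}$ shows that $U^1_{R'}$ and $U^2_{R'}$ are at distance at least $ce^{-h(R')/\ell}$. So each face $R'$ has a side $i$ such that $\varrho$ is comparable to $\varrho(x_{R'})$ on $U^i_{R'}$. Use that side in (F2). Also, there is $v\in\mathcal F$ that differs from $\vartheta_R$ by a constant on each cone in $\{\varrho\le r_0\}$, with $r_0$ independent of the ray.

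Let $A(r)$ and $B(r)$ be $\mathcal N(v)$ and $\|v\|$ with the sums restricted to vertices where $\varrho\le r$. By (3.1), $B(r)\lesssim A(Cr)$. For small $r$ and large $M$, let $\chi$ be $M^{-1}\log(r/\varrho)$ truncated to $[0,1]$. Put
$$\Pi=\operatorname{Ext}(\chi\nabla v)=\widehat{\chi\nabla v}-S,$$
where $S$ is the sum of potentials.

Group the faces by $\varrho(x_{R'})\asymp e^{-i}$ and $\lfloor h(R')/\ell\rfloor=i+j$, where $j\ge-C$. By (3.5), Lemma 3.1 and (F1), one group contributes $\lesssim e^{-j}A(Cr)/M$ to $\|S\|$. There are at most $M+C$ values of $i$, and the regions where different groups vary have bounded overlap in $i$. Hence $\|S\|\lesssim M^{-1/2}A(Cr)$.

On a cone $C(x)$, the function $\widehat{\chi\nabla v}$ equals $\chi(x)v$ plus a constant and an error. By (3.1), the contribution of these errors to $E_n$ tends to zero. So the first variation of $\|\vartheta_R\|^Q$ in the direction $\Pi$ gives
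$$B(e^{-M}r)^Q\le B(Cr)^{Q-1}\|S\|.$$
We also have $\|\Pi\|\le B(r)+\|S\|$. The function $\Pi-v$ is constant on each cone in $\{\varrho\le ce^{-M}r\}$, and by (F3) it does not jump across top edges there. Thus (4.2) gives
$$A(ce^{-M}r)\lesssim B(r)+\|S\|.$$

Together these yield $A(ce^{-2M}r)\lesssim M^{-1/(2Q)}A(Cr)$. For a suitable $M=K^Q$, the resulting factor is at most $1/2$. Iteration gives $g_v(x)=O(e^{-c|x|/(\ell M)})$ along the ray, uniformly in the ray. ∎

### 5.2 Estimates independent of the exponent

The rate in Lemma 5.2 is very poor. It serves as the a priori bound for a much better estimate.

Let $U$ be a finite union of cones. A bounded $v\in\mathcal F$ is a *De Giorgi function on $U$* if it is Hölder on $U$, and
$$\|w\|\lesssim\|\psi\|$$
whenever $\psi$ is a finite rational combination of potentials and $w\in\mathcal F$ is a truncation of $\pm v$ by $\psi$ that vanishes off $U$. By Lemmas 5.1 and 5.2, $\vartheta_R-\theta^1_R$ is such a function off $U^1_R$, and $\vartheta_R+\theta_R^2$ is one off $U^2_R$.

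**Lemma 5.3 (Maximum principle).** *Let $v$ be a De Giorgi function on $U$. Let $\eta$ be supported on the inner arcs of $R$, with $\eta(\partial R)=0$, and suppose $a+\hat\eta$ takes only the values $0,1$. Suppose $\zeta=a+\operatorname{Ext}\eta$ vanishes off $U\neq\Omega$. If $v\le t$ on $U_{R'}$ whenever $\eta(\partial R')\ne0$, then $v\le t$ on $\{\zeta=1\}$.*

*Proof.* Off these sets $U_{R'}$, the function $\zeta$ is locally constant with values $0,1$. For large $H$, the function $w=\min((v-t)_+,H\zeta)$ is therefore a truncation of $v$ by $0$. So $w$ is constant, and it vanishes off $U$. ∎

For a vertex $y$, define the local amplitude
$$A(v;y)=\Big(\sum_{x\in C(y)}2^{-Q(|x|-|y|)/\ell}\,o_v(x)^Q\Big)^{1/Q}\lesssim\mathcal N(v).$$

**Theorem 5.4.** *Let $v$ be a De Giorgi function on $U=C^i_R(L/2)$. For $L_1\le s\le\ell/2-L_1$,*
$$\sup_{U^i_R[s-L,s+L]}|v-v(R^i_s)|\lesssim m^{3/4}A(v;R^i_{L/2}).$$

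*Proof.* For a face $P$, write $y_P=P^1_{L/2}$. For $\delta>0$, let $D(\delta)\ge2$ be the least number such that
$$\sup_{U_P}u\le u(y_P)+D(\delta)\,m\,A(u;y_P)+\delta\tag{5.1}$$
for all $u=(v-t_0)_+$ and all faces with $C(y_P)\subset U$. Down to depth $J\ell$ in $C(y)$, the vertex function $u$ varies by $\lesssim2^JmA(u;y)$. Hölder continuity controls the remainder. Hence $D(\delta)$ grows at most polynomially in $1/\delta$.

*Step 1: a barrier.* Consider a side $j$ of a face $P$ with $C^j_P(L/2)\subset U$. Let $a<a'$ and $\ell'$ be such that $I=[a-\ell'-5L,a'+\ell'+5L]$ is inner. Suppose $t\ge0$, $H>0$ is rational, and $u\le t+H$ on $U_{P'}$ for all successors $P'$ sharing an edge with $I$. By Lemma 5.3, the same bound holds on $U^j_P[a-\ell'-4L,a'+\ell'+4L]$.

Let $1+\hat\eta_0$ equal $0$ on $[a-3L,a'+3L]$, be linear on the two adjacent arcs of length $\ell'$, and equal $1$ elsewhere. Spread it for $J$ generations, and put
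$$\zeta=1+\operatorname{Ext}(\eta_0+\dots+\eta_{J-1}),\qquad w=\big(\min(u,t+H)-t-H\zeta\big)_+\in\mathcal F.$$
By (S3), $0\le\zeta\le1$.

Call $P'\in\mathcal G_J$ *bad* if $\sup_{U_{P'}}u>t$, and let $\mathcal B$ be the set of bad faces. On $U_{P'}$ for the other faces, $w=0$. So $w$ is a truncation of $v$ by a rational combination of the bad potentials alone. By (S2) and (F1),
$$\mathcal N(w)\lesssim m^{-1}H(\lambda/\ell')\kappa^{J-1}(\#\mathcal B)^{1/Q}.$$

On $U^j_P[a-2L,a'+2L]$ we have $w=(u-t)_+$. The vertex function $w$ vanishes near the top of $P$, so it is $\lesssim m\mathcal N(w)$ within distance $\ell$ of there. Apply (5.1) to $(u-t)_+$ on the successors along $[a-L,a'+L]$, and then Lemma 5.3. We get
$$\sup_{U^j_P[a,a']}u\le t+\delta+K\,D(\delta)\,H(\lambda/\ell')\kappa^{J-1}(\#\mathcal B)^{1/Q}.\tag{5.2}$$

*Step 2: $D(\delta)\lesssim1$.* Take $j=1$, $[a,a']=[\ell/9,\ell/3]$ and $\ell'=\ell/20$. Write $D=D(\delta)$ and $A=A(u;y_P)$, which we may assume positive. Choose $t=u(y_P)+K2^JmA+\delta$.

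By (5.1) we may take $H\lesssim DmA$, and every bad face has $A(u;y_{P'})>A/D$. Their cones are disjoint, so $(\#\mathcal B)^{1/Q}\le2^JD$. Thus (5.2) gives
$$D(2\delta)\lesssim2^J+(2\kappa)^JD^3.$$
Choose $J=\lceil\frac12\log_2D\rceil$. Since $\kappa\le2^{-7}$, we obtain $D(2\delta)\le KD(\delta)^{1/2}$. Hence $D(\delta)\le K^2D(2^{-n}\delta)^{2^{-n}}$. By polynomial growth, the right side tends to $K^2$. So (5.1) holds with $D\lesssim1$ and $\delta=0$.

*Step 3: short arcs.* Return to side $i$ of $R$, and put $A=A(v;R^i_{L/2})$. Take $u=v-\inf v$, $[a,a']=[s-L,s+L]$, $\ell'=L_1/2$ and $J=1$. Choose $t=u(R^i_s)+Km^{3/4}A$.

By Step 2 we may take $H\lesssim mA$, and every bad face has $A(u;y_{P'})>m^{-1/4}A$. So $(\#\mathcal B)^{1/Q}\le2m^{1/4}$. Since $\lambda/\ell'\lesssim m^{-3/4}$, the last term of (5.2) is $\lesssim m^{1/2}A$. Apply the same argument to $-v$. ∎

### 5.3 Hölder potentials with controlled oscillation

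Put
$$\mathcal D_v(R)=\max_{i=1,2}\ \sup_{U^i_R[L_1-L,L_1+L]}|v-v(R^i_{L_1})|,\qquad \mathcal D(v)=\limsup_n\|\mathcal D_v\|_{\ell^Q(h(R)=n)}.$$

**Corollary 5.5.** *There is a system of potentials that are Hölder with rate $\gamma$ and satisfy $\mathcal D(\theta^i_R)\lesssim m^{-1/4}$.*

*Proof.* Put $s_0=L_1$ and $s_1=\ell/2-L_1$. The function $\vartheta_R-\theta^1_R$ varies by $\lesssim m^{-1/4}$ on each of the two remaining arcs of $\partial R$. So the increments of $\vartheta_R$ from $s_0$ to $s_1$ on the two sides differ by almost $1$. On some side $i$, the increment has absolute value at least $1/3$.

By Theorem 5.4, there is a $10$-Lipschitz map $F:\mathbb R\to[0,1]$ such that $F(\vartheta_R)=j$ on $U^i_R[s_j-L,s_j+L]$ for $j=0,1$. Define $\varphi_R$ to be $F(\vartheta_R)$ on $U^i_R[s_0,s_1]$, to be $1$ on $C^i_R(s_1)$, and to be $0$ elsewhere.

We check that $\varphi_R\in\theta^i_R+\mathcal F$. Obtain $\zeta_j\in\theta^i_R+\mathcal F$ from $\mathbf 1_{C^i_R(s_j)}$ by cancelling the periods on successors with their potentials. If $v\in\mathcal F$ agrees with $\vartheta_R$ on $C^i_R(L/2)$, then
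$$\varphi_R=\zeta_1+(\zeta_0-\zeta_1)F(v),$$
which proves the claim. The function $\varphi_R$ is Hölder and $\|\varphi_R\|\lesssim1/m$. Theorem 5.4, applied to faces of large height, gives $\mathcal D(\varphi_R)\lesssim m^{-1/4}$.

The new potentials are obtained from $\hat\eta^i_R$ by cancelling the period on each successor $R'$ with $\pm\varphi_{R'}$. The coefficients have norm $\lesssim\kappa N_Q\lesssim1$ and the tubes are disjoint, so the estimates persist. The values lie in $[0,1]$ by (S3). ∎

We use this system from now on. Theorem 1.3(3) follows from (F4). Also, by (2.2) and Lemma 3.1,
$$\mathcal D(v^{[n]})\lesssim m^{3/4}\|v\|.\tag{5.3}$$

## 6 Topological characterization of the energy

### 6.1 Widths

A *cycle* is a possibly infinite set of faces that contains each edge an even number of times. The cycles form a vector space $\mathcal Z$ over $\mathbb F_2$. Let $[R]$ be the coordinate functional of the face $R$. A *class* is a finite sum of these functionals.

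Let $\Lambda(z)\subset\partial G$ be the limit set of a cycle $z$. For a continuous function $u$ on $\partial G$ and a non-zero class $\alpha$, define the *width*
$$\operatorname{wd}_u(\alpha)=\inf\{\operatorname{diam}u(\Lambda(z)):z\in\mathcal Z,\ \alpha(z)=1\}.$$

Let $f$ be a quasi-isometry with quasi-inverse $\bar f$. We use the same letters for the boundary maps. Since $X$ is contractible and cocompact, $f$ extends to a chain map $f_\#$ that sends each cell into a uniformly bounded neighbourhood of the image of its vertices. The composite $\bar f_\#f_\#$ is chain homotopic to the identity with the same control. There are no $3$-cells, so it is the identity on $\mathcal Z$.

Thus $f_\#$ is an automorphism of $\mathcal Z$, and $\Lambda(f_\#z)=f(\Lambda(z))$. The map $f^*\alpha=\alpha\circ f_\#$ is an automorphism of the space of classes, and
$$\operatorname{wd}_{u\circ f}(f^*\alpha)=\operatorname{wd}_u(\alpha).\tag{6.1}$$

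**Lemma 6.1.** *If a cycle $z$ contains $R$ and $R^i_s$ is inner, then $\Lambda(z)$ contains the end of a ray in $U^i_R[s-L,s+L]$.*

*Proof.* The cycle contains a second face through an edge of $R$ at $R^i_s$, and this face is a successor. Repeat with that face. The tubes obtained are nested and determine the ray. ∎

### 6.2 A basis of cycles

For each vertex $x$ choose a safe child $\hat x$, and call $\{x,\hat x\}$ a *marked* edge. For each unmarked edge $e=\{x,y\}$, choose a face $P_e$ that contains $e$ and follows the marked edges upwards for $\sigma$ steps from both $x$ and $y$. By (2.1), there are at least $cNq^{-2\sigma}$ choices. Call the faces $P_e$ *pivots*.

Order edges by the sum of the heights of their ends. Since $\hat x$ and $\hat y$ are safe, $e$ is the unique lowest unmarked edge of $P_e$.

Let $R$ be a face that is not a pivot. Starting from $R$, repeatedly remove a lowest unmarked edge $e$ from the mod 2 boundary by adding $P_e$. The limit $z_R$ has a boundary made of marked edges. The marked edges form disjoint rays, so they support no non-zero $1$-cycle. Hence $z_R$ is a cycle. Its vertices lie on $R$ or in the cones $C(\hat x)$ with $x\in\partial R$.

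A cycle made only of pivots is zero, as one sees from a lowest edge $e$ with $P_e$ in it. So every cycle is the locally finite sum of the $z_R$ over its non-pivot faces. It follows that the non-pivot classes $[R]$ form a basis, with
$$\alpha=\sum_R\alpha(z_R)[R].\tag{6.2}$$

Pivots can be chosen to avoid any two given faces. So the classes $[R]$ are non-zero and distinct. We can also choose two disjoint families of pivots, so all faces are covered by two bases.

**Lemma 6.2.** *Choose the marked children, and then the pivots, independently and uniformly. For Hölder $u\in\mathcal F$ and $n\ge1$,*
$$\Big(\mathbb E\sum_{h(R)\le n}\big(\operatorname{diam}u(\Lambda(z_R))\big)^Q\Big)^{1/Q}\lesssim n^{1/Q}\,m\,\|u\|,$$
*where the sum is over non-pivots.*

*Proof.* The pivots of unmarked edges of $R$ have *step* $0$. The pivots of the other unmarked edges of a step $j$ pivot have step $j+1$. Let $M_j(R)$ be the largest oscillation of $u$ on a pivot of step $j$. The diameter is at most $\operatorname{osc}_{\partial R}u+2\sum_jM_j(R)$.

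If a given face $P=P_e$ has step $j$, there are vertices $y_0\in\partial R,\ y_1,\dots,y_j\in e$ in ascending order with gaps at most $\ell$, such that the path from each $y_i$ to $y_{i+1}$ starts with $\sigma$ marked edges.

There are at most $2\ell^{j+1}$ choices of $e$ and these vertices, and at most $N$ choices of $R$. The marking has probability at most $2^{-\sigma j}$. Given the marks, $P_e=P$ has probability at most $Cq^{2\sigma}/N$. Therefore
$$\mathbb E\sum_{h(R)\le n}M_j(R)^Q\le C\ell^{j+1}q^{2\sigma}2^{-\sigma j}\sum_{h(P)\le n+(j+1)\ell}(\operatorname{osc}_{\partial P}u)^Q.$$
Take $Q$-th roots, apply Lemma 3.1, and sum over $j$. ∎

### 6.3 Proof of Theorem 1.3(4)

Let $u\in\mathcal F$ be Hölder. The vertex function $u\circ f$ has exponentially decaying increments, and
$$\sum_{i\le n}\mathcal N_i(\nabla(u\circ f))^Q\le C_f\,n\,\|u\|^Q.$$
By (3.1) and (4.1), its boundary function $v=u\circ f$ is a Hölder element of $\mathcal F$ with $\|v\|\le C_f\|u\|$. We must remove the dependence on $f$.

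By (F4) and lower semicontinuity of $\mathcal N$, we may assume that $u$ has rate $\gamma$. We may also assume $\|v\|>0$. Let $v'$ be a convex combination of the $v^{[n]}$ with $\|v-v'\|\le\delta\le\|v\|/2$. Write $v'\circ\bar f=u+u'$. Then $\|u'\|\le C_f\delta$, and $u'$ is Hölder with a rate independent of $\delta$.

By Lemma 6.1,
$$\operatorname{wd}_{v'}([R])\ge|v'(R^1_{L_1})-v'(R^2_{L_1})|-2\mathcal D_{v'}(R).$$
For rooted faces at one height, the first term differs from $|W_{v'}(R)|$ by an error of norm $\lesssim\varepsilon m\|v'\|$. Combining (3.2), (4.2) and (5.3), we get for large $n$
$$\sum_{h(R)\le n}\operatorname{wd}_{v'}([R])^Q\ge n\,(m\|v\|/K)^Q.\tag{6.3}$$
There are at most $C_Gq^n$ terms, so widths at most $q^{-n}$ contribute $o(1)$.

For a function $\phi$, put $r_\phi(R)=\operatorname{diam}\phi(\Lambda(z_R))$. By (6.2), every class of $\phi$-width greater than $t$ lies in the span of the $[R]$ with $r_\phi(R)>t$. Since two bases cover the faces, (6.1) gives
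$$\#\{R:\operatorname{wd}_{v'}([R])>t\}\le2\,\#\{R:r_{u+u'}(R)>t\}\qquad(t>0).$$
So the sum in (6.3) is at most
$$o(1)+2^{Q+1}\sum_{\phi\in\{u,u'\}}\ \sum_{r_\phi(R)>q^{-n}/2}r_\phi(R)^Q.$$

For large $n$, Hölder continuity restricts the inner sums to $h(R)\le Cn/\gamma$ for $u$, and to $h(R)\le C_fn$ for $u'$. Take expectations and apply Lemma 6.2. Since $\gamma^{-1/Q}\lesssim1$, we obtain $\|v\|\le K\|u\|+C_f\delta$. Let $\delta\to0$. ∎

## 7 Rigidity

### 7.1 Quasi-isometries permute the faces

**Proposition 7.1.** *For every quasi-isometry $f$ and every face $R$, the class $f^*[R]$ is the class of a face.*

*Proof.* After composing with a translation, we may assume that $R$ passes through $1$. Put $\Theta=\mathbf e(\vartheta_R)$. It is a Hölder complex-valued element of $\mathcal F$ with $\|\Theta\|\lesssim1/m$. It is non-constant by the proof of Corollary 5.5.

*Step 1: only $[R]$ can have large $\Theta$-width.* We claim that $\Theta$ oscillates by $\lesssim m^{-1/4}$ on every cone whose apex is not on $\partial R$. For cones branching from the arcs $[L_1-L,\ell/2-L_1+L]$, this is Theorem 5.4. For the others, apply Lemma 5.3 to $\pm(\vartheta_R-\theta^1_R)$ and the indicators of
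$$\Omega\setminus\big(C^1_R(L_1)\cup C^2_R(L_1)\big)\qquad\text{and}\qquad C^1_R(\ell/2-L_1)\cup C^2_R(\ell/2-L_1).$$

The boundary of a face $R'\ne R$ consists of boundedly many single edges, paths inside such cones, and paths of length less than $\lambda$ in $\partial R$. So $\Theta$ also oscillates by $\lesssim m^{-1/4}$ on $\partial R'$.

Choose all marked children off $\partial R$. Then $R$ is not a pivot, and $\operatorname{diam}\Theta(\Lambda(z_{R'}))\lesssim m^{-1/4}$ for every non-pivot $R'\ne R$. By (6.2),
$$\operatorname{wd}_\Theta(\alpha)\ge1/4\quad\Longrightarrow\quad\alpha=[R].\tag{7.1}$$

*Step 2: a face with non-zero winding number.* Put $Z=\Theta\circ f$. By Theorem 1.3(4), $\mathcal N(Z)\lesssim1/m$. Since $|Z|=1$ on $\Omega$, its averages satisfy $|Z(x)|\ge1/2$. Define the form
$$\omega(x,y)=\frac1{2\pi}\operatorname{Arg}\frac{Z(y)}{Z(x)}.$$
Its periods are integers, and only finitely many are non-zero.

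Suppose they all vanish. Then $Z$ has a continuous logarithm on $\partial G$, so $\Theta=\mathbf e(\phi)$ with $\phi$ continuous on $\partial G$. We have $\phi\in\mathcal F$, and $\vartheta_R-\phi$ is locally constant on $\Omega$. Minimality gives $\|\vartheta_R\|=0$, so $\Theta$ is constant, a contradiction.

Let $P$ be a face with non-zero period and with $h(P)$ maximal.

*Step 3: regularity of $Z$ above $P$.* Fix $U=C^i_P(L/2)$. For each face $R'$ with non-zero period, $U$ misses one of $U^1_{R'}$ and $U^2_{R'}$. Otherwise its apex, which is higher than $h(R')+\lambda$, would lie on both sides of $R'$. Using those sides in (F2), we obtain a Hölder $v\in\mathcal F$ with $\mathbf e(v)=Z$ on $U$. By (3.1) applied to $\omega$, we have $A(v;P^i_{L/2})\lesssim1/m$.

We show that $v$ is a De Giorgi function on $U$. Let $w\in\mathcal F$ be a truncation of $\pm v$ by a rational combination $\psi$ of potentials, with $w=0$ off $U$. Let $j$ be a common denominator of the coefficients. Both $w$ and $\Psi=\mathbf e(j\psi)$ are Hölder elements of $\mathcal F$. On $\{w>0\}$, the continuous function $Z^{\pm j}\Psi^{-1}\mathbf e(-jw)$ takes finitely many values.

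Put $\tilde w=w\circ\bar f$. Choose a continuous $\tilde\psi$ on the Cantor set $\Omega$ with $\mathbf e(j\tilde\psi)=\Psi\circ\bar f$. By Theorem 1.3(4), $\|\tilde\psi\|\lesssim\|\psi\|$.

Fix $\delta>0$. By uniform continuity, $\pm\vartheta_R-\tilde\psi-\tilde w$ is constant on every sufficiently high cone that meets $\{\tilde w>\delta\}$. So $(\tilde w-\delta)_+$ is a truncation of $\pm\vartheta_R$ by $\tilde\psi$. Lemma 5.1 and Theorem 1.3(4) give $\mathcal N((w-\delta)_+)\lesssim\|\psi\|$. Letting $\delta\to0$ proves the claim.

*Step 4: conclusion.* By Theorem 5.4, for $L_1\le s\le\ell/2-L_1$ we have
$$|Z-Z(P^i_s)|\lesssim m^{-1/4}\quad\text{on }U^i_P[s-L,s+L].$$
The values of $Z$ on $\partial P$ wind around $0$, so they have diameter at least $1/2$. Each is within $Km^{-1/4}$ of one of these $Z(P^i_s)$. Lemma 6.1 gives $\operatorname{wd}_Z([P])\ge1/4$. By (6.1) and (7.1), $[P]=f^*[R]$. ∎

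### 7.2 Recovering the edges

A *relation* is a finite set of faces whose classes sum to zero. For a finite set $\phi$ of edges, let $F(\phi)$ be the set of faces containing an odd number of them. By linear duality, the relations are exactly the sets $F(\phi)$. Adding the star of a vertex to $\phi$, modulo 2, does not change $F(\phi)$. Put $t=N/k$.

**Lemma 7.2.** *A non-empty relation $F$ with at most $1.05\,t$ faces equals $F(\{e\})$ for an edge $e$.*

*Proof.* Partition the vertices into *blocks*. Each safe vertex is a block. Each top edge, with the $2\lambda$ tree edges below each of its ends, is a block. An *exit* of a block is a tree edge from it to a child outside it. Assign each edge to the block that contains it or has it as an exit.

Give a block the mean height of its two ends. This increases strictly along exits. Enumerate the blocks by non-decreasing height. Write $F=F(\phi)$ so that the last block $B$ with an edge in $\phi$ is as early as possible.

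By adding stars at vertices of $B$, remove the internal edges of $B$ from $\phi$. By minimality, $\phi$ then contains some but not all exits of $B$. A face through two exits of $B$ and the path between them keeps ascending through later blocks. So it lies in $F$ if exactly one of these exits lies in $\phi$.

We count such faces with (2.1), in units of $(1+o(1))t$.

- If $B$ is a safe vertex, there are at least $(q-1)/q$.
- If $B$ is a path and one of its vertices has exits of both kinds, that vertex and a neighbour give at least $(q-2)/q+(q-1)/q^2$.
- Otherwise two adjacent vertices have exits of opposite kinds. With a third consecutive vertex they give at least $(q-1)^2(q^{-2}+q^{-3})$.

In every case, at least $(5/9-o(1))t$ faces of $F$ meet a path with at most three vertices.

Repeat the argument with a spanning tree based on that path. If the new last block had height greater than $4$, its faces would avoid the path. This would give $\#F\ge(10/9-o(1))t$, which is impossible. So $\phi$ can be chosen inside a ball of radius $6$, which is a tree.

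Let $Y$ be a minimal subtree of this ball such that $\phi$ can be chosen among the edges with exactly one end in $Y$. Suppose $Y$ has more than one vertex. By minimality, each leaf has outer edges both in and out of $\phi$. Each leaf then gives at least $(2/3-o(1))t$ faces of $F$ that meet $Y$ only there. Two leaves give too many.

So $Y$ is a vertex. If $j$ of its $2k$ edges lie in $\phi$, then $\#F=(1+o(1))\,t\,j(2k-j)/q$. This forces $j\in\{1,2k-1\}$. ∎

*Proof of Theorem 1.1.* Apply Proposition 7.1 to $f$ and $\bar f$. We obtain a permutation $\pi$ of the faces with $f^*[R]=[\pi R]$.

The class $f^*[R]$ is represented by faces uniformly close to $\bar f(x_R)$. Up to translation there are finitely many such configurations, and each represents at most one face. Hence $\pi R$ is uniformly close to $\bar f(x_R)$.

The permutation $\pi$ preserves relations. By Lemma 7.2, it permutes the sets $F(\{e\})$. By (2.1) and connectedness of face intersections, two distinct edges lie on $(1+o(1))t/q$ common faces if they are adjacent, and on at most $(1+o(1))t/q^2$ otherwise. So $\pi$ induces a permutation of the edges that preserves adjacency.

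The Cayley graph has no triangles, so maximal sets of pairwise adjacent edges are stars. Thus $\pi$ comes from an automorphism of $X$.

By (R3), this automorphism preserves the unsigned label of every edge. By (R4), it then preserves the word read around any face from any starting vertex. So it preserves all labels and is a left translation. The map $\bar f$, and therefore $f$, is at bounded distance from a left translation. ∎

*Proof of Corollary 1.2.* The group $G$ acts faithfully on its boundary, so its quasi-isometry group is $G$ itself. This gives (2).

If $H$ is quasi-isometric to $G$, its quasi-action on $G$ gives a homomorphism $H\to G$. Quasi-isometries of $G$ with fixed constants and equal boundary maps are uniformly close. So this homomorphism has finite kernel and finite-index image, which proves (1).

Statement (3) follows because quasisymmetries of $\partial G$ extend to quasi-isometries [BS]. ∎

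## 8 Conjectures and open problems

The density $d_0$ given by the proof is very small, and §2 uses small cancellation throughout. The theorem says nothing about larger densities.

**Conjecture 8.1.** Theorem 1.1 holds for every $0<d<1/2$.

The exponent $Q$ has the order that Mackay found for the conformal dimension. We have not needed to identify the two, or to decide attainment.

**Problem 8.2.** Is the Ahlfors regular conformal dimension of $\partial G$ attained at small positive density? As in [MS], one can look for an optimal measure among the energy measures of functions in $\mathcal F$.
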